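\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand\EE{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\RR{\mathbb R}
\newcommand\TT{\mathbb T}
\newcommand\ZZ{\mathbb Z}
\newcommand\cA{\mathcal A}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cK{\mathcal K}
\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
\newcommand\mm{\mathsf m}
\newcommand\dd{\mathrm d}
\newcommand\td{t_{\mathrm{dis}}}
\newcommand\HS{\mathrm{HS}}
\newcommand\op{\mathrm{op}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

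\title{Sharp Dissipation Times for Controllable Transport Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to constants, the dissipation time of a passive scalar on $\TT^d$ stirred by any smooth, controllable transport noise. It is $|\log\nu|$ plus the inverse of an explicit lattice minimum, which depends on the noise only through one linear subspace of $\RR^d$. In particular, every bracket-generating family of mean-free incompressible vector fields mixes exponentially, with no assumption on the two-point or projective motion. Without controllability, we compute the limit of the rescaled decay rate and characterize exponential mixing in two dimensions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Stirring and Diffusion in Random Flows}

Consider a passive scalar on $\TT^d=\RR^d/2\pi\ZZ^d$, $d\ge2$, which is carried by a white-in-time velocity and diffuses with strength $\nu\in(0,1]$:
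\begin{equation}\label{eq:spde}
\dd f+\sum_k\sigma_k\cdot\nabla f\circ\dd W^k_t=\nu\Delta f\,\dd t .
\end{equation}
The $W^k$ are independent Brownian motions. The family $\Sigma=\{\sigma_k\}$ is finite or countable, and consists of smooth divergence-free vector fields with $\sum_k\|\sigma_k\|_{C^n}^2<\infty$ for every $n$. We normalize Lebesgue measure, let $H$ be the space of mean-free $L^2$ functions, and write $\Phi^\nu_t:H\to H$ for the random solution operator.

The noise is absent from the energy balance $\frac{\dd}{\dd t}\|f\|^2=-2\nu\|\nabla f\|^2$, which by itself only guarantees decay after a time $\nu^{-1}$. To measure the true speed, set $N_\nu(t)=\sup_{\|f\|=1}\EE\|\Phi^\nu_tf\|^2$ and define the \emph{dissipation time} and the \emph{decay rate} by
\[
\td(\nu)=\inf\{t:N_\nu(t)\le\tfrac12\},\qquad \gamma(\nu)=-\lim_{t\to\infty}\tfrac1t\log N_\nu(t).
\]
We call $\Sigma$ \emph{exponentially mixing} if $\EE\|\Phi^0_t\|^2_{H^s\to H^{-s}}\le Ce^{-ct}$ for some $s,c,C>0$.

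Extending the deterministic criterion of \cite{CKRZ}, Coti Zelati, Hairer and Villringer \cite[Theorem 1]{CHV} proved that $\nu\td(\nu)\to0$ if and only if no non-zero finite dimensional subspace of $H\cap H^1$ is invariant under all the $\sigma_k\cdot\nabla$. Their criterion comes with no rate, although they obtain sharp rates for shear flows.

Exponential mixing has been proved under hypotheses of a different kind. The results of \cite{DKK,GY}, which build on \cite{BS}, assume ellipticity or hypoellipticity of both the two-point motion and the projective process; see \cite{BBPS,BCZG} for related methods. DeWitt and Dolgopyat \cite{DD} obtain an essential spectral gap when every covector is expanded on average, and with Zhang \cite{DDZ} they obtain a spectral gap under a stronger hyperbolicity condition. Our aim is to find the exact order of $\td$, assuming only that the noise can steer a single particle.

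\subsection{The Dissipation Time of a Controllable Noise}
Let $G$ be the group generated by the flows $e^{t\sigma_k}$. We say that $\Sigma$ is \emph{controllable} if $G$ acts transitively on $\TT^d$. By Chow's theorem, this holds whenever the $\sigma_k$ and their iterated brackets span every tangent space. Define the linear subspace
\[
\cA=\bigl\{a\in\RR^d:\ \exists\,\chi\in C^\infty(\TT^d)\text{ such that }\sigma_k\cdot(a+\nabla\chi)\text{ is constant for every }k\bigr\}.
\]
For $a\in\cA$, the flow changes the coordinate $a\cdot x+\chi(x)$ of all particles by the same amount. Set
\[
\mu(\nu)=\min_{\ell\in\ZZ^d\setminus\{0\}}\bigl(\dist(\ell,\cA)^2+\nu|\ell|^2\bigr).
\]
Constants implied by $\lesssim$ and $\asymp$ may depend on $\Sigma$, but never on $\nu$.

\begin{theorem}\label{thm:main}
If $\Sigma$ is controllable, then for $\nu\in(0,1]$,
\[
\gamma(\nu)\asymp\mu(\nu),\qquad \td(\nu)\asymp|\log\nu|+\frac1{\mu(\nu)} .
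\]
Moreover, there is $t_*\asymp\td(\nu)$ such that the Hilbert--Schmidt norm of the solution operator satisfies
\begin{equation}\label{eq:HSmain}
\EE\|\Phi^\nu_t\|_{\HS}^2\le e^{-\gamma(\nu)(t-t_*)},\qquad t\ge t_* .
\end{equation}
\end{theorem}

The dichotomy of \cite{CHV} thereby becomes a quantitative trichotomy.

\begin{corollary}\label{cor:tri}
Let $\Sigma$ be controllable and $q=\dim\cA$. Exactly one of the following holds.
\begin{enumerate}
\item[(i)] $\cA=\{0\}$. Then $\td\asymp1+|\log\nu|$ and $\gamma\asymp1$.
\item[(ii)] $\cA\ne\{0\}$ and $\cA\cap\ZZ^d=\{0\}$. Then $q\le d-2$ and $\nu^{-q/d}\lesssim\td=o(\nu^{-1})$.
\item[(iii)] $\cA\cap\ZZ^d\ne\{0\}$. Then $\td\asymp\nu^{-1}$.
\end{enumerate}
The noise is exponentially mixing if and only if \textup{(i)} holds, and the mixing is then uniform in $\nu$. If every $\sigma_k$ has zero mean, then \textup{(i)} holds.
\end{corollary}

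\begin{remark}
On $\TT^2$, case (ii) cannot occur, so a controllable noise which enhances dissipation at all does so at the optimal logarithmic speed. For $d\ge3$, every subspace of dimension at most $d-2$ arises as $\cA$ (Section~\ref{sec:examples}).
\end{remark}

\begin{remark}
Since \eqref{eq:HSmain} controls the operator norm, the decay holds for all initial data simultaneously, including data that depend on the noise.
\end{remark}

\subsection{Noise Without Controllability}
The next result applies to every $\Sigma$. We call $\Sigma$ \emph{ergodic} if all $G$-invariant $L^2$ functions are constant. We write $S^*\TT^d$ for the bundle of cotangent rays, on which $G$ acts by $g\cdot\xi=\xi\circ(Dg)^{-1}$.

\begin{theorem}\label{thm:general}
\textup{(a)} One has $\gamma^{-1}\lesssim\td\lesssim\gamma^{-1}\log(\gamma/\nu)$ and
\[
\lim_{\nu\to0}\frac{\gamma(\nu)}\nu=\gamma_*:=\inf_V\frac2{\dim V}\sum_i\|\nabla\phi_i\|^2 .
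\]
Here $V$ ranges over the non-zero finite dimensional subspaces of $H\cap H^1$ invariant under all the $\sigma_k\cdot\nabla$, $\{\phi_i\}$ is an orthonormal basis of $V$, and $\inf\emptyset=\infty$.

\textup{(b)} Suppose that $\Sigma$ is ergodic and that $G$ preserves no probability measure on $S^*\TT^d$. Then $\gamma\asymp1$, $\td\asymp1+|\log\nu|$, and $\Sigma$ is exponentially mixing. If $d=2$, these two conditions are also necessary for exponential mixing.
\end{theorem}

\begin{remark}
For smooth noise and the space $H$, part (a) contains \cite[Theorem 1]{CHV}, which is also stated for $C^2$ fields. Theorem~\ref{thm:main} is false without controllability (Section~\ref{sec:examples2}). For non-controllable noise in dimension $d\ge3$, we do not obtain a geometric condition that is both necessary and sufficient for exponential mixing.
\end{remark}

\subsection{Outline of the Article and Main Ideas}
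As in \cite{CHV}, we work with the self-adjoint generator of the two-point motion (Section~\ref{sec:two}). Under controllability alone, the two-point motion may be very degenerate and some covectors may never be expanded.

In Section~\ref{sec:geom} we isolate an invariant subbundle $D\subset T\TT^d$ whose covectors are all expanded. The topology of the torus forces the brackets of $D$ to generate all directions except those detected by $\cA$, unless $\cA$ contains an integer vector. This part relies on ideas of Furstenberg \cite{Fur,FK}, applied to stochastic flows by Baxendale \cite{Bax}, and on the theory of transversally complete foliations \cite{Mol}. A criterion in the same spirit, for affine maps of nilmanifolds, is due to Bekka and Guivarc'h \cite{BG}.

In Section~\ref{sec:poinc} we turn expansion along $D$ into a Poincar\'e inequality. A fixed number of independent words of length $n$ expand all covectors of $D$ by $e^{cn}$. An almost invariant function that is regular at scale $r$ is therefore regular at scale $e^{cn}r$. By reversibility this costs only a factor $n$ in energy, while localizing to $n$ consecutive scales costs only $n^{-2}$. Independent words in general position are also used in \cite{DDZ}, there together with multilinear Kakeya estimates.

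Section~\ref{sec:time} proves Theorem~\ref{thm:main} by a version of Nash's argument \cite{Nash}, and Section~\ref{sec:general} proves Theorem~\ref{thm:general}. Two technical lemmas are proved in the appendix.

\section{The Two-Point Operator}\label{sec:two}

We identify a kernel $F(x,y)$ with the corresponding Hilbert--Schmidt operator, whose operator norm is $\|F\|_\op$. Let $H_2\subset L^2(\TT^d\times\TT^d)$ consist of the kernels with zero mean in each variable. With $\hat\sigma_k=\sigma_k(x)\cdot\nabla_x+\sigma_k(y)\cdot\nabla_y$, put
\[
\cE(F)=\frac12\sum_k\|\hat\sigma_kF\|^2,\qquad \cE_\nu(F)=\cE(F)+\nu\|\nabla F\|^2 .
\]
The self-adjoint operator $L_\nu$ on $H_2$ with form $\cE_\nu$ is elliptic, so it has discrete spectrum and smooth eigenfunctions. As in \cite{CHV}, It\^o's formula gives
\begin{equation}\label{eq:semigroup}
e^{-tL_\nu}F=\EE\bigl[\Phi^\nu_tF(\Phi^\nu_t)^*\bigr].
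\end{equation}
We refer to \cite{Kun} for standard facts on stochastic flows and on \eqref{eq:spde}.

\begin{lemma}\label{lem:two}
For every $\Sigma$ the following hold.
\begin{enumerate}
\item[(a)] $\gamma(\nu)$ is the smallest eigenvalue of $L_\nu$, and $2\nu\le\gamma(\nu)\lesssim1$.
\item[(b)] For $0<s\le t$, $\ \EE\|\Phi^\nu_t\|_\HS^2\le e^{-\gamma(t-s)}\EE\|\Phi^\nu_s\|_\HS^2\lesssim(\nu s)^{-d/2}e^{-\gamma(t-s)}$.
\item[(c)] $\td\gtrsim|\log\nu|+\gamma^{-1}$.
\item[(d)] If $\gamma_0=\inf_\nu\gamma(\nu)>0$ and $s>d/4$, then $\EE\|\Phi^\nu_t\|^2_{H^s\to H^{-s}}\le C_se^{-\gamma_0t}$ for all $\nu\in[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda_1$ be the smallest eigenvalue. Poincar\'e's inequality and a fixed test function give $2\nu\le\lambda_1\lesssim1$. Let $\Pi$ be the projection onto finitely many non-zero Fourier modes and $F_t=e^{-tL_\nu}\Pi$. By \eqref{eq:semigroup}, $\|F_t\|_\op\le1$ and
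\begin{equation}\label{eq:Y}
Y(t):=\|F_t\|^2=\langle e^{-2tL_\nu}\Pi,\Pi\rangle=\EE\|\Pi\Phi^\nu_{2t}\Pi\|_\HS^2,\qquad Y'=-2\cE_\nu(F_t).
\end{equation}
Thus $Y'\le-2\lambda_1Y$. Each Fourier mode in $x$ contributes at most $\|F_t\|_\op^2\le1$ to $Y$, so $\|\nabla F_t\|^2\ge R^2(Y-CR^d)$ for all $R>0$. Optimizing gives $Y'\le-c\nu Y^{1+2/d}$, hence $Y(t)\lesssim(\nu t)^{-d/2}$. Letting $\Pi$ increase to the identity proves (b) with $\lambda_1$ in place of $\gamma$.

An eigenfunction for $\lambda_1$ is smooth, hence of trace class. Inserting its singular value decomposition in \eqref{eq:semigroup} and taking trace norms gives $e^{-\lambda_1t}\le N_\nu(t)$. This proves (a), (b), and $\td\ge\gamma^{-1}\log2$.

The double commutator of $\sigma_k\cdot\nabla$ with $\Delta$ has order two. It\^o's formula therefore gives $\EE\|\nabla\Phi^\nu_tf\|^2\le e^{Ct}\|\nabla f\|^2$, uniformly in $\nu$. The energy balance for a fixed smooth $f$ yields $N_\nu(t)\ge1-C\nu e^{Ct}$, and (c) follows.

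Finally, $B=(-\Delta)^{-s}$ is Hilbert--Schmidt, and
\[
\EE\|B^{1/2}\Phi^\nu_tB^{1/2}\|_\HS^2=\langle e^{-tL_\nu}B,B\rangle\le e^{-\gamma_0t}\|B\|_\HS^2 .
\]
This is (d) for $\nu>0$. The case $\nu=0$ follows from Fatou's lemma, as $\Phi^\nu_tf\to\Phi^0_tf$ in mean square.
\end{proof}

\section{Invariant Structures of a Controllable Noise}\label{sec:geom}

Let $\Sigma$ be controllable. By Sussmann's orbit theorem \cite{Sus}, the fields $g_*\sigma_k$, $g\in G$, span every tangent space. By Cartan's formula, a closed one-form $\alpha$ is $G$-invariant if and only if every $\alpha(\sigma_k)$ is constant. An invariant form that vanishes at one point vanishes everywhere, so an exact invariant form is zero. Hence each $a\in\cA$ determines a unique invariant closed form $\alpha_a=a\cdot\dd x+\dd\chi_a$, which we take with $\int\chi_a=0$. It satisfies
\begin{equation}\label{eq:ck}
\alpha_a(g_*\sigma_k)=c_k(a):=a\cdot\int\sigma_k\,\dd x ,
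\end{equation}
so the map $a\mapsto(c_k(a))_k$ is injective on $\cA$. We write $\cF_\cA=\bigcap_{a\in\cA}\ker\alpha_a$.

By compactness, $\{\sigma_1,\dots,\sigma_{k_0}\}$ is controllable for large $k_0$. The corresponding subspaces decrease to $\cA$, by uniqueness of the correctors, so they equal $\cA$ for large $k_0$. Discarding vector fields only decreases $\cE$. In this section and the next we therefore assume that $\Sigma$ is finite.

We shall need to pass to covers and quotients. A \emph{system} is a closed manifold $M$ of positive dimension, homotopy equivalent to a torus, with a smooth probability volume and divergence-free fields $\sigma_1,\dots,\sigma_{k_0}$ whose flows act transitively. We regard $G$ as the free product of $k_0$ copies of $\RR$, so that it acts on every system. Let $\mm$ be the law of $e^{t\sigma_k}$, where $k$ and $t\in[-1,1]$ are uniformly distributed. It is symmetric. Let $g_n$ be the product of $n$ independent elements of law $\mm$. The following standard consequences of transitivity are proved in the appendix.

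\begin{lemma}\label{lem:hom}
On a system, invariant fields of tensors or of subspaces are smooth, and they correspond bijectively to the objects at one point that are fixed by its stabilizer. Consider a measurable field of tensors, of subspaces, or of probability measures on projective spaces. If it is invariant almost everywhere under $\mm$-almost every $g$, then it agrees almost everywhere with a continuous invariant field. The volume is the only $\mm$-stationary probability measure on $M$.
\end{lemma}

\subsection{Expansion and Neutrality}
Let $E$ be an invariant subquotient of $TM$, or the dual of one, with any smooth metric. By Lemma~\ref{lem:hom}, the random walk is ergodic, so its Lyapunov exponents on $E$ are constants. Their sum is zero, because $\mm$ is symmetric and $\int_M\log|\det g|_{E_x}|\,\dd x$ changes sign when $g$ is inverted.

We call $E$ \emph{neutral} if all its exponents vanish, or equivalently if none is positive. Line bundles are neutral. Neutrality passes to invariant subbundles, quotients and duals. It also passes to extensions, since the exponents of a block triangular cocycle are those of its diagonal blocks; see \cite{FK,Kif}.

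\begin{lemma}\label{lem:exp}
Suppose that $E$ has no non-zero neutral invariant subbundle. Then there are $m\in\mathbb N$ and $c>0$ such that, for all large $n$, independent copies $g^1,\dots,g^m$ of $g_n$ satisfy with probability at least $1/2$
\begin{equation}\label{eq:exp}
\max_{i\le m}|g^i\xi|\ge e^{cn}|\xi|\qquad\text{for all }\xi\in E .
\end{equation}
\end{lemma}

\begin{proof}
We claim that for some $n_0$ one has $\EE\log|g_{n_0}\xi|\ge1$ for all unit vectors $\xi$. Otherwise, Krylov--Bogolyubov averaging and ergodic decomposition give an ergodic stationary measure $\rho$ on the projective bundle of $E$ with $\iint\log(|g\xi|/|\xi|)\,\dd\mm\,\dd\rho\le0$. It projects to the volume. Let $V_x$ be the span of the support of its conditional measure $\rho_x$.

Stationarity gives $gV_x\subset V_{gx}$ almost surely. Integrating dimensions shows that equality holds, so $V$ is an invariant subbundle by Lemma~\ref{lem:hom}. By Birkhoff's theorem, almost every $V_x$ has a basis of vectors whose growth rates are almost surely non-positive. So $V$ is neutral, a contradiction.

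As $\log|g_{n_0}\xi|$ is bounded, the claim gives $\EE|g_{n_0}\xi|^{-s}\le e^{-s/2}$ for a small $s>0$. Iterating and using Markov's inequality, we find $c,c'>0$ with
\[
\PP(|g_n\xi|\le2e^{cn})\lesssim e^{-c'n}\qquad\text{for all unit }\xi .
\]
The function $\xi\mapsto|g_n\xi|$ is $e^{Cn}$-Lipschitz on the unit sphere bundle, which has an $e^{-Cn}$-net with at most $e^{C'n}$ points. Take $m>C'/c'$ and apply a union bound over the net.
\end{proof}

We call an invariant subbundle $S\subset TM$ \emph{strongly irreducible} if no proper non-zero subspace of $S_x$ has a finite orbit under the stabilizer of $x$.

\begin{lemma}\label{lem:conf}
If $S$ is neutral and strongly irreducible, then the stabilizer of $x$ acts conformally for some inner product on $S_x$.
\end{lemma}

\begin{proof}
Let $G$ act unitarily on half-densities on the projective bundle of $S$, and let $T$ be the $\mm$-average of this action. If $A=Dg|_{S_x}$ and $r$ is the rank of $S$, the Jacobian of $g$ over $x$ is at least $(\|A\|\|A^{-1}\|)^{-r}$. Jensen's inequality and neutrality give $\langle T^n1,1\rangle\ge e^{-o(n)}$. As $T$ is a self-adjoint, positivity preserving contraction, there are unit vectors $u_j$ with $\langle Tu_j,u_j\rangle\to1$. A weak limit of the densities $|u_j|^2$ is a $G$-invariant probability measure.

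By Lemma~\ref{lem:hom}, applied to its conditional measures, the stabilizer fixes a probability measure on the projective space of $S_x$. By Furstenberg's lemma \cite[Section 3.2]{Zim}, a linear group with this property is relatively compact modulo scalars, or has a finite orbit of proper non-zero subspaces. The second possibility is excluded.
\end{proof}

\subsection{Invariant Foliations}
For an invariant subbundle $S\subset TM$, let $S^1=S$ and let $S^{j+1}$ be spanned by $S^j$ and the brackets of sections of $S$ with sections of $S^j$. These are invariant, hence smooth subbundles. They stabilize at an integrable subbundle, the \emph{hull} of $S$. Given an integrable subbundle $\cF$, a smooth function is \emph{basic} if its differential vanishes on $\cF$.

\begin{lemma}\label{lem:fol}
Let $\cF\subset TM$ be invariant and integrable. Then one of the following holds.
\begin{enumerate}
\item[(F1)] There is an equivariant fibre bundle $p:M\to W$ onto a system, with connected fibres and $\cF\subset\ker\dd p$.
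\item[(F2)] Every basic function is constant, and $\cF=\bigcap_{i\le q}\ker\alpha_i$ for some $q\ge0$ and some pointwise independent, invariant closed one-forms $\alpha_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The differentials of basic functions span an invariant subbundle $\mathcal B\subset T^*M$. Suppose first that $\mathcal B\ne0$. Choose finitely many basic functions whose differentials span $\mathcal B$ everywhere. Together they form a map of constant rank, and the components of its level sets are the leaves of the annihilator of $\mathcal B$. These leaves are compact. They have trivial holonomy, since the map is injective on small transversals. By Reeb stability, the leaf space $W$ is a closed manifold and $p:M\to W$ is a fibre bundle. The action of $G$ and the volume descend to $W$.

It remains to show that $W$ is a homotopy torus. The lift $\widetilde M\to\widetilde W$ to universal covers is a fibration whose fibre $Z$ is a manifold. Fix a coefficient field, and let $i,j$ be the top degrees in which $\widetilde W$ and $Z$ have non-zero homology. The corner term $H_i(\widetilde W)\otimes H_j(Z)$ of the Serre spectral sequence survives. As $\widetilde M$ is contractible, $i=0$. This holds over every field, so $\widetilde W$ is contractible. The group $\pi_1(W)$ is then torsion-free, and it is a quotient of the abelian group $\pi_1(M)$. This proves (F1).

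Suppose now that $\mathcal B=0$. Let $\mathfrak l$ be the Lie algebra of vector fields whose flows preserve $\cF$, modulo those tangent to $\cF$. Its elements are the sections of $TM/\cF$ that are parallel along leaves for the Bott connection. Finitely many of them, $X_i$, span every fibre, because the $g_*\sigma_k$ do. The metric dual to $\sum X_i\otimes X_i$ is parallel along leaves. The inner product of any two elements of $\mathfrak l$ is therefore basic, hence constant. So evaluation $\mathfrak l\to T_xM/\cF_x$ is an isomorphism for every $x$.

Its inverse defines an $\mathfrak l$-valued one-form $\vartheta$ with kernel $\cF$, and every $\vartheta(\sigma_k)$ is constant. Evaluating on representatives of $\mathfrak l$ gives $\dd\vartheta+\frac12[\vartheta,\vartheta]=0$. Let $\mathsf L$ be the simply connected Lie group with algebra $\mathfrak l$. Then $\vartheta$ integrates to a submersion $\widetilde M\to\mathsf L$, equivariant under a homomorphism $\pi_1(M)\to\mathsf L$. Let $\Gamma$ be the closure of the image of this homomorphism. We obtain a submersion $M\to\Gamma\backslash\mathsf L$ that is constant on leaves. Since $\mathcal B=0$, we must have $\Gamma=\mathsf L$. Thus $\mathsf L$ is abelian, $\dd\vartheta=0$, and the components of $\vartheta$ are the required forms.
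\end{proof}

\begin{proposition}\label{prop:neutral}
If $TM$ is neutral, then $M$ carries a non-exact invariant closed one-form with integer periods.
\end{proposition}

\begin{proof}
We use induction on $e=\dim M$.

\emph{Step 1: reductions.} Choose a non-zero subspace of $T_xM$ of least dimension among those with a finite orbit under the stabilizer. Its $G$-orbit in the Grassmann bundle is a connected finite cover of $M$. This cover is a system, and its tautological subbundle $S$ is strongly irreducible. A form as in the statement descends from the cover, by summing over the deck group, which acts trivially on $H^1$, and multiplying by an integer. So we may assume that $S\subset TM$.

Let $\cS$ be the hull of $S$. If (F1) holds for $\cS$, then $\dim W<e$ and $TW$ is neutral, and we pull back a form from $W$. We therefore assume (F2), with forms $\alpha_1,\dots,\alpha_q$ and $q<e$.

\emph{Step 2: an invariant metric.} By Lemma~\ref{lem:conf}, an element of the stabilizer acts on $S_x$ as an isometry times a scalar $\lambda>0$. The space $S^j_x/S^{j-1}_x$ is an equivariant quotient of $S_x^{\otimes j}$, so all eigenvalues on it have modulus $\lambda^j$. The action on $T_xM/\cS_x$ is trivial, and the total determinant has modulus one. Hence $\lambda=1$, and $S$ has an invariant metric.

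\emph{Step 3: an invariant vector field.} A non-trivial combination of the $\alpha_i$ vanishes nowhere, so it is not exact. Complete the $\alpha_i$ to closed forms $\alpha_1,\dots,\alpha_e$ representing a basis of $H^1(M;\RR)$, and define $X$ by $\iota_X\mathrm{vol}=\alpha_1\wedge\dots\wedge\alpha_{e-1}$. Then $X$ is divergence-free and tangent to $\cS$. Since $M$ has the cohomology ring of a torus, $\int\alpha_e(X)\ne0$.

For every closed one-form $\omega$, function $f$, and vector fields $Y,Y'$,
\[
\int f\,\omega([Y,Y'])=\int\omega\bigl(\dv(fY')Y-\dv(fY)Y'\bigr).
\]
So a section of $S^{j+1}$ can be replaced by a section of $S^j$ having the same integrals against all closed forms. It follows that the closed affine space
\[
\Bigl\{Z\in L^2(M;S):\int\omega(Z)=\int\omega(X)\text{ for all closed }\omega\Bigr\}
\]
is non-empty. It does not contain zero, and it is $G$-invariant because $g^*\omega-\omega$ is exact. The action on $L^2(M;S)$ is isometric by Step 2. The element $Z$ of least norm is therefore invariant, and smooth by Lemma~\ref{lem:hom}. It is divergence-free and $\int\alpha_e(Z)\ne0$. Irreducibility gives $\cS=S=\RR Z$.

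\emph{Step 4: conclusion.} The field $g_*\sigma_k-\sigma_k$ is annihilated by $\alpha_1,\dots,\alpha_q$, so it equals $uZ$ for some function $u$. It is divergence-free, so $Zu=0$, and $u$ is constant by (F2). Its integral against $\alpha_e$ vanishes, so $u=0$. The $\sigma_k$ thus commute. By transitivity, $M$ is a torus on which $G$ acts by translations, and the conclusion follows.
\end{proof}

\begin{proposition}\label{prop:D}
Let $\Sigma$ be controllable on $\TT^d$, with $\cA\cap\ZZ^d=\{0\}$. There is an invariant subbundle $D\subset T\TT^d$ of rank at least two, with hull $\cF_\cA$, such that $D^*$ has no non-zero neutral invariant subbundle.
\end{proposition}

\begin{proof}
Let $D$ have least rank among the invariant subbundles for which $T\TT^d/D$ is neutral. Suppose that $V\subset D^*$ is invariant and neutral, with annihilator $D'\subset D$. Then $D/D'\cong V^*$ is neutral, and so is the extension $T\TT^d/D'$. Hence $V=0$. In particular, $D^*$ has no invariant line subbundle. So $D$ does not have rank one, and every $\alpha_a$ vanishes on $D$. The hull $\cF$ of $D$ is thus contained in $\cF_\cA$.

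If (F1) held for $\cF$, then $TW$ would be neutral, its pull-back being a quotient of $T\TT^d/D$. Proposition~\ref{prop:neutral} would then produce a non-zero element of $\cA\cap\ZZ^d$. So (F2) holds, which gives $\cF\supset\cF_\cA$ and $D\ne0$.
\end{proof}

\section{A Poincar\'e Inequality for the Two-Point Motion}\label{sec:poinc}

In this section $u,v$ are functions on $\TT^d\times\TT^d$, and vector fields act on the first variable only. Put $\pi(g)u(x,y)=u(g^{-1}x,g^{-1}y)$ and
\[
\cD(u)=\int\|\pi(g)u-u\|^2\,\dd\mm(g),
\]
so that $\cD\le2\cE$. The operator $T=\int\pi(g)\,\dd\mm$ is a self-adjoint contraction, and $1-t^n\le n(1-t)$ on $[-1,1]$. Therefore
\begin{equation}\label{eq:rev}
\EE\|\pi(g_n)u-u\|^2=2\langle(1-T^n)u,u\rangle\le n\,\cD(u).
\end{equation}
For a subbundle $E\subset T\TT^d$, let $\dd_Eu$ be the restriction of $\dd_xu$ to $E$. We measure regularity along $E$ at scale $r$ by the seminorm
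\[
\cK_E(r,u)=\inf_{v\in C^\infty}\bigl(\|u-v\|^2+r^2\|\dd_Ev\|^2\bigr)^{1/2}.
\]
It increases with $r$, and $\cK_E(\lambda r,u)\le\lambda\cK_E(r,u)$ for $\lambda\ge1$. Let $D$ be as in Proposition~\ref{prop:D} and write $\cF=\cF_\cA$. Our goal is the following.

\begin{proposition}\label{prop:poinc}
For every $u\in L^2(\TT^d\times\TT^d)$, one has $\cK_\cF(1,u)^2\lesssim\cD(u)$.
\end{proposition}

\subsection{Smoothing Along Vector Fields}
For a family $Y=(Y_1,\dots,Y_p)$ of vector fields, let $Y_I$ denote the iterated bracket indexed by a word $I$. Let $e^{tY_j}$ act on functions by composition with the flow, and put
\[
\Omega_Y(r,u)=\max_j\sup_{|t|\le r}\|e^{tY_j}u-u\| .
\]
The next lemma is a variant of the smoothing procedure of H\"ormander \cite{Hor}, organized through a free nilpotent algebra as in \cite{RS}. It is proved in the appendix. What matters is that $C$ does not depend on the vector fields.

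\begin{lemma}\label{lem:smooth}
For all $p,N$ there is $C=C(p,N)$ with the following property. Let $Y_1,\dots,Y_p$ be smooth sections of $\cF$. There is $r_0\in(0,1]$, uniform over $C^\infty$-bounded families $Y$, such that for all $r\le r_0$ and $u\in L^2$,
\[
\inf_{v\in C^\infty}\Bigl(\|u-v\|+\sum_{1\le|I|\le N}r^{|I|}\|Y_Iv\|\Bigr)\le C\bigl(\Omega_Y(r,u)+\cK_\cF(r^N,u)\bigr).
\]
\end{lemma}

Let $X_1,\dots,X_d$ be the orthogonal projections of the coordinate fields onto $D$, so that $|\dd_Du|^2=\sum|X_ju|^2$. Choose $\kappa$ such that the $X_I$ with $|I|\le\kappa$ span $\cF$ everywhere.

\begin{lemma}\label{lem:hor}
For $r\le1$, $\ \Omega_X(r,u)+\cK_\cF(r^\kappa,u)\lesssim\cK_D(r,u)$.
\end{lemma}

\begin{proof}
Both terms on the left are seminorms bounded by $C\|u\|$. So it suffices to bound them by $Cr\|\dd_Du\|$ for smooth $u$. This is clear for $\Omega_X$. Lemma~\ref{lem:smooth} with $Y=X$ and $N=2\kappa$ gives, for $r\le r_0$,
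\[
\cK_\cF(r^\kappa,u)\le Cr\|\dd_Du\|+C\cK_\cF(r^{2\kappa},u).
\]
Fix $r_1\le r_0$ with $Cr_1\le\frac12$. The quantity $A=\sup_{r\le r_1}r^{-1}\cK_\cF(r^\kappa,u)$ is finite and satisfies $A\le C\|\dd_Du\|+A/2$. This treats $r\le r_1$, and the range $r\in[r_1,1]$ follows by scaling.
\end{proof}

\subsection{Passing to Larger Scales}

\begin{lemma}\label{lem:double}
There are $c,C_1>0$ such that, for every large $n$, there is $r_n\in(0,1]$ with
\[
\cK_D(e^{cn}r,u)^2\le C_1\bigl(\cK_D(r,u)^2+n\,\cD(u)\bigr)\qquad\text{for all }r\le r_n,\ u\in L^2 .
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:exp} to $E=D^*$. By \eqref{eq:rev}, we can choose $g^1,\dots,g^m\in(\supp\mm)^n$ which satisfy \eqref{eq:exp} and
\[
\sum_i\|\pi(g^i)u-u\|^2\le2mn\,\cD(u).
\]
The $md$ vector fields $Y_{ij}=\pi(g^i)^{-1}X_j\pi(g^i)$ are sections of $D$. For fixed $n$, they lie in a $C^\infty$-bounded set independent of $u$. By \eqref{eq:exp},
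\[
\sum_{i,j}\|Y_{ij}v\|^2=\sum_i\|\dd_D\pi(g^i)v\|^2=\sum_i\|g^i\cdot\dd_Dv\|^2\ge e^{2cn}\|\dd_Dv\|^2 .
\]
Lemma~\ref{lem:smooth} with $p=md$ and $N=\kappa$ therefore gives, for $r\le r_n$,
\[
\cK_D(e^{cn}r,u)\le C(md,\kappa)\bigl(\Omega_Y(r,u)+\cK_\cF(r^\kappa,u)\bigr).
\]
Since $\pi$ is unitary, Lemma~\ref{lem:hor} gives
\[
\Omega_Y(r,u)=\max_i\Omega_X(r,\pi(g^i)u)\lesssim\cK_D(r,u)+\max_i\|\pi(g^i)u-u\|,
\]
and also $\cK_\cF(r^\kappa,u)\lesssim\cK_D(r,u)$. None of these constants depends on $n$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:poinc}}
We use an IMS-type localization \cite{Sim} in logarithmic frequency. Let $\Lambda\ge0$ be the self-adjoint operator for which $\|\Lambda v\|^2$ is the closure of the form $\|\dd_Dv\|^2$ on $C^\infty$. Then
\begin{equation}\label{eq:spec}
\cK_D(r,u)^2=\Bigl\langle\frac{r^2\Lambda^2}{1+r^2\Lambda^2}u,u\Bigr\rangle .
\end{equation}
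Fix a large integer $J$, and set $n=\lceil3J/c\rceil$ and $R=1/r_n$. Constants below are independent of $J$.

\emph{Step 1: localization.} Let $P_0=\mathbf 1_{[0,R]}(\Lambda)$ and $P_a=\mathbf 1_{(Re^{a-1},Re^a]}(\Lambda)$ for integers $a\ge1$. Put $\epsilon_0=R^{-1}\|\Lambda P_0u\|$ and $\epsilon_a=\|P_au\|$. By \eqref{eq:spec}, $\sum_a\epsilon_a^2\le2\cK_D(1/R,u)^2$.

Let $U=\pi(g)$ with $g\in\supp\mm$. Invariance of $D$ gives $\|\Lambda U^{\pm1}v\|\le C\|\Lambda v\|$. Using this directly for $a>b$, and taking adjoints for $a<b$, we obtain
\[
\|P_aUP_bu\|\le Ce^{-|a-b|}\epsilon_b,\qquad a\ne b .
\]
For $j\ge0$, let $\eta_j(a)=\cos(\frac\pi2(a/J-j))$ if $|a/J-j|\le1$, and $\eta_j(a)=0$ otherwise. Then $\sum_j\eta_j(a)^2=1$ and $\sum_j|\eta_j(a)-\eta_j(b)|^2\le C|a-b|^2/J^2$. Put $\Theta_j=\sum_a\eta_j(a)P_a$ and $u_j=\Theta_ju$. By the inequalities of Minkowski and Young,
\[
\sum_j\|[U,\Theta_j]u\|^2\le\sum_a\Bigl(\sum_b\frac{C|a-b|}Je^{-|a-b|}\epsilon_b\Bigr)^2\le\frac C{J^2}\cK_D(1/R,u)^2 .
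\]
As $(U-1)u_j=\Theta_j(U-1)u+[U,\Theta_j]u$, it follows that
\begin{equation}\label{eq:ims}
\sum_j\cD(u_j)\le2\cD(u)+CJ^{-2}\cK_D(1/R,u)^2 .
\end{equation}

\emph{Step 2: the estimate on each piece.} Let $s_0=1/R$ and $s_j=e^{-(j-1)J}/R$ for $j\ge1$. On the spectral support of $u_j$ we have $s_j\Lambda\le e^{2J}$, and also $s_j\Lambda\ge1$ if $j\ge1$. Hence \eqref{eq:spec} gives
\[
\cK_D(e^{-cn}s_j,u_j)^2\le e^{-2cn}(1+e^{4J})\cK_D(s_j,u_j)^2,\qquad \cK_D(1/R,u_j)^2\le2\cK_D(s_j,u_j)^2 .
\]
For large $J$, we have $C_1e^{-2cn}(1+e^{4J})\le\frac12$. Lemma~\ref{lem:double} with $r=e^{-cn}s_j$ then yields
\[
\cK_D(1/R,u_j)^2\le4C_1n\,\cD(u_j).
\]

\emph{Step 3: summation.} By \eqref{eq:spec} and \eqref{eq:ims},
\[
\cK_D(1/R,u)^2=\sum_j\cK_D(1/R,u_j)^2\le8C_1n\,\cD(u)+\frac{Cn}{J^2}\cK_D(1/R,u)^2 .
\]
Since $n\asymp J$, we can fix $J$ so large that the last term is absorbed. Finally, Lemma~\ref{lem:hor} gives $\cK_\cF(1,u)\lesssim\cK_D(1,u)\le R\,\cK_D(1/R,u)$. \qed

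\section{The Dissipation Time}\label{sec:time}

\subsection{Comparison with a Linear Foliation}
For a function $u$ on $\TT^d$, define $\cK(u)=\cK_{\cF_\cA}(1,u)$ as before. The next lemma avoids having to conjugate $\cF_\cA$ to the linear foliation with direction $\cA^\perp$.

\begin{lemma}\label{lem:lin}
There is a linear operator $\cR$, bounded on $L^2(\TT^d)$ and on $H^1(\TT^d)$, such that for $u\in H$,
\[
\|u\|^2\lesssim\cK(u)^2+\sum_{\ell\ne0}|\widehat{\cR u}(\ell)|^2,\qquad
\sum_\ell\min\bigl(1,\dist(\ell,\cA)^2\bigr)|\widehat{\cR u}(\ell)|^2\lesssim\cK(u)^2 .
\]
\end{lemma}

\begin{proof}
Let $Q$ be the orthogonal projection onto $\cA$. Define $\theta:\RR^d\to\cA$ by $a\cdot\theta(x)=a\cdot x+\chi_a(x)$. This is a submersion with $\ker\dd\theta=\cF_\cA$, and $\theta(x+z)=\theta(x)+Qz$ for $z\in2\pi\ZZ^d$. Choose periodic vector fields which $\dd\theta$ maps to a fixed basis of $\cA$. Composing their flows gives a diffeomorphism $\Xi:\cA\times\mathcal L\to\RR^d$, where $\mathcal L=\theta^{-1}(0)$ and $\theta(\Xi(b,\cdot))=b$. In particular, $\mathcal L$ is connected.

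Let $\bar u(b)$ be the average of $u\circ\Xi(b,\cdot)$ over a fixed small ball in $\mathcal L$. For bounded $B\subset\RR^d$, the norm $\|u-\bar u\circ\theta\|_{L^2(B)}$ is at most $C_B\|u\|$. It is also at most $C_B\|\dd_{\cF_\cA}u\|$, by Poincar\'e's inequality on a large connected domain in $\mathcal L$. Hence
\begin{equation}\label{eq:loc1}
\|u-\bar u\circ\theta\|_{L^2(B)}\le C_B\cK(u).
\end{equation}
As $u$ is periodic, it follows that $\bar u(\cdot+Qz)-\bar u$ is $O(\cK(u))$ in $L^2_{\mathrm{loc}}(\cA)$ for each $z\in2\pi\ZZ^d$.

Take $\psi\in C_c^\infty(\RR^d)$ whose $2\pi\ZZ^d$-translates sum to one, and set
\[
\cR u(x)=\sum_{z\in2\pi\ZZ^d}\psi(x+z)\,\bar u(Q(x+z)).
\]
This operator is bounded on $L^2$ and $H^1$, it satisfies $\cR1=1$, and
\begin{equation}\label{eq:loc2}
\|\cR u-\bar u\circ Q\|_{L^2(B)}\le C_B\cK(u).
\end{equation}
Together, \eqref{eq:loc1} and \eqref{eq:loc2} give $\|u\|\lesssim\|\cR u\|+\cK(u)$ for all $u\in L^2$. Applying this to $u-\widehat{\cR u}(0)$ proves the first inequality. Since $\bar u\circ Q$ is invariant under translations in $\cA^\perp$, \eqref{eq:loc2} gives $\|\cR u(\cdot+h)-\cR u\|\lesssim\cK(u)$ for $h$ in the unit ball of $\cA^\perp$. Squaring and averaging over $h$ proves the second.
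\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Write $\|\ell\|_\nu^2=\dist(\ell,\cA)^2+\nu|\ell|^2$. This is the square of a Euclidean norm on $\RR^d$. Note that $\nu\le\mu\le2$.

\emph{Step 1: upper bound on $\gamma$.} Let $\ell\ne0$, $a=Q\ell$ and $\delta=|\ell-a|$, and suppose that $\delta$ is small. Then $|a|\ge\frac12$. The function $f=\exp i(\ell\cdot x+\chi_a)$ satisfies
\[
\sigma_k\cdot\nabla f=ic_k(a)f+i\,\sigma_k\cdot(\ell-a)f .
\]
Integrating gives $|c_k(a)\int f|\le\delta\|\sigma_k\|_\infty$. By the injectivity in \eqref{eq:ck}, $|\int f|\lesssim\delta$. Thus $u=f-\int f$ has $\|u\|^2\ge\frac12$ and $\|(\sigma_k\cdot\nabla-ic_k(a))u\|\le2\delta\|\sigma_k\|_\infty$. The kernel $F=u(x)\overline{u(y)}\in H_2$ therefore satisfies
\begin{equation}\label{eq:test}
\|F\|\ge\tfrac12,\qquad \cE_\nu(F)\lesssim\|\ell\|_\nu^2 .
\end{equation}
Take $\ell$ attaining $\mu$. If $\delta$ is small, we obtain $\gamma\lesssim\mu$. Otherwise $\mu\gtrsim1\gtrsim\gamma$. By Lemma~\ref{lem:two}(c), $\td\gtrsim|\log\nu|+1/\mu$.

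\emph{Step 2: the rational case.} If $\cA\cap\ZZ^d\ne\{0\}$, then $\mu\asymp\nu$. The remaining claims follow from Lemma~\ref{lem:two}(a), and (b) with $s=C/\nu$. From now on, let $\cA\cap\ZZ^d=\{0\}$.

\emph{Step 3: a Nash inequality.} Let $0<\lambda\le1$. If $\|\ell\|_\nu^2\ge\lambda$, then $\min(1,\dist(\ell,\cA)^2)+\nu|\ell|^2\ge\lambda$. So Lemma~\ref{lem:lin} gives, for $u\in H\cap H^1$,
\[
\lambda\|u\|^2\lesssim\cK(u)^2+\nu\|\nabla u\|^2+\lambda\sum_{0<\|\ell\|_\nu^2<\lambda}|\widehat{\cR u}(\ell)|^2 .
\]
Apply this to $u=F(\cdot,y)$, for $F\in H_2\cap H^1$, and integrate in $y$. By Proposition~\ref{prop:poinc}, the first two terms contribute $O(\cE_\nu(F))$. Each term of the sum contributes $\|F^*\cR^*e^{i\ell\cdot x}\|^2\lesssim\|F\|_\op^2$.

The sum is empty if $\lambda\le\mu$. Taking $\lambda=\min(1,\mu)$ thus proves $\gamma\gtrsim\mu$. In general, lattice points are $\sqrt\mu$-separated for $\|\cdot\|_\nu$, so the sum has at most $3^d(\lambda/\mu)^{d/2}$ terms. Hence
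\begin{equation}\label{eq:nash}
\lambda\|F\|^2\lesssim\cE_\nu(F)+\lambda(\lambda/\mu)^{d/2}\|F\|_\op^2 .
\end{equation}

\emph{Step 4: decay.} Let $F_t$ and $Y$ be as in \eqref{eq:Y}. Take $\lambda=\min(1,c_0\mu Y^{2/d})$ in \eqref{eq:nash}, with $c_0$ small enough to absorb the last term. We find
\[
Y'\le-cY\min(1,\mu Y^{2/d}),\qquad Y(1)\lesssim\nu^{-d/2}.
\]
As long as $\mu Y^{2/d}\ge1$, the function $Y$ decays at a fixed exponential rate, so this stage lasts a time $O(1+|\log\nu|)$. Afterwards $(Y^{-2/d})'\gtrsim\mu$, so $Y\le1$ after a further time $O(1/\mu)$. These bounds are uniform in $\Pi$. Thus $\EE\|\Phi^\nu_{t_*}\|_\HS^2\le1$ for $t_*=C(|\log\nu|+1/\mu)$. Lemma~\ref{lem:two}(b) gives \eqref{eq:HSmain}, and then $\td\le t_*+\gamma^{-1}\log2\lesssim t_*$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:tri}]
In case (i) we have $\mu\asymp1$, and Lemma~\ref{lem:two}(d) gives uniform mixing. In case (iii) we have $\mu\asymp\nu$. In case (ii), Proposition~\ref{prop:D} gives $d-q\ge2$. Also $\mu/\nu\to\infty$, since no non-zero lattice point lies in $\cA$. The ellipsoid $\{\|\cdot\|_\nu^2\le\lambda\}$ has volume $\asymp\lambda^{d/2}\nu^{-q/2}$, so Minkowski's theorem gives $\mu\lesssim\nu^{q/d}$.

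If $\cA\ne\{0\}$, this last bound provides $\ell\ne0$ with $\delta=\dist(\ell,\cA)$ arbitrarily small. For the smooth function $u$ of Step 1, \eqref{eq:test} and Jensen's inequality give
\[
\EE|\langle\Phi^0_tu,u\rangle|^2=\lim_{\nu\to0}\langle e^{-tL_\nu}F,F\rangle\ge\tfrac14e^{-C\delta^2t}.
\]
This rules out exponential mixing. Finally, if all $\sigma_k$ have zero mean, then \eqref{eq:ck} forces $\cA=\{0\}$.
\end{proof}

\subsection{Examples}\label{sec:examples}
Let $\cA_0\subset\RR^d$ have dimension at most $d-2$. Let $\Sigma$ consist of the coordinate fields $e_j$ and the shears $\sin(x_j)\,b$, where $1\le j\le d$ and $b$ runs through a basis of $\cA_0^\perp\cap e_j^\perp$. This family is controllable, and its invariant forms have constant coefficients. So $\cA$ is the orthogonal complement of all the vectors $b$. The spaces $\cA_0^\perp\cap e_j^\perp$ have codimension at most one in $\cA_0^\perp$ and have trivial intersection, so they span $\cA_0^\perp$. Hence $\cA=\cA_0$.

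For instance, the line $\cA_0=\RR(1,2^{1/3},2^{2/3})\subset\RR^3$ is badly approximable: $\dist(\ell,\cA_0)\gtrsim|\ell|^{-1/2}$. Theorem~\ref{thm:main} then gives $\td\asymp\nu^{-1/3}$, so the exponent in Corollary~\ref{cor:tri}(ii) is attained.

\section{General Transport Noise}\label{sec:general}

We now drop the assumption of controllability and keep the notation $\pi(g)$.

\subsection{Proof of Theorem~\ref{thm:general}(a)}
The bounds on $\td$ follow from Lemma~\ref{lem:two}(c), and (b) with $s=1/\gamma$. Next, the quantity
\[
\gamma(\nu)/\nu=\min_{\|F\|=1}\bigl(\nu^{-1}\cE(F)+\|\nabla F\|^2\bigr)
\]
increases as $\nu\downarrow0$. By Rellich's theorem and lower semicontinuity, its limit is the infimum of $\|\nabla F\|^2$ over unit $F\in H_2\cap H^1$ with $\cE(F)=0$.

Such an $F$ commutes with the action of $G$ on $H$. The eigenspaces $V_j$ of $FF^*$ with eigenvalues $s_j^2>0$ are thus finite dimensional and invariant. If $\{\phi^j_i\}_i$ is an orthonormal basis of $V_j$, then
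\[
\|\nabla_xF\|^2=\sum_js_j^2\sum_i\|\nabla\phi^j_i\|^2\ge\frac{\gamma_*}2\sum_js_j^2\dim V_j=\frac{\gamma_*}2 .
\]
The same holds for $\nabla_yF$, using $F^*F$. The reverse inequality follows by taking for $F$ the normalized projection onto $V$. \qed

\subsection{Proof of Theorem~\ref{thm:general}(b)}
\emph{Sufficiency.} We first show that a bounded sequence $F_n$ in $L^2(\TT^{2d})$, with $\|\pi(g)F_n-F_n\|\to0$ for all $g$, has a convergent subsequence. Weak limits are invariant, so we may assume $F_n\rightharpoonup0$. By \cite{Ger}, along a subsequence there is a positive measure $\rho$ on $S^*\TT^{2d}$ such that $\langle AF_n,F_n\rangle\to\int a\,\dd\rho$ for every classical pseudodifferential operator $A$ of order zero with principal symbol $a$.

Conjugating $A$ by $\pi(g)$ shows that $\rho$ is invariant. The invariant sets $\{\xi\ne0\}$ and $\{\eta\ne0\}$ of rays $(x,y;\xi,\eta)$ cover $S^*\TT^{2d}$, and each maps equivariantly to $S^*\TT^d$. The hypothesis forces $\rho=0$, so $\|F_n\|\to0$.

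In particular, the invariant kernels form a finite dimensional space. So the sum $\mathcal V$ of all finite dimensional invariant subspaces of $L^2(\TT^d)$ is finite dimensional. If $\{\phi_i\}$ is an orthonormal basis of $\mathcal V$, then $\sum|\phi_i|^2$ is invariant, hence constant. Thus $\mathcal V$ is a finite dimensional $*$-algebra of bounded functions, spanned by the indicators of a finite partition. Each flow permutes the atoms continuously in time, so it fixes them. By ergodicity, $\mathcal V$ consists of constants.

If $\inf_\nu\gamma(\nu)=0$, there are unit $F_n\in H_2$ with $\cE(F_n)\to0$. A subsequence converges to a non-zero invariant $F\in H_2$, and an eigenspace of $FF^*$ gives a non-zero subspace of $\mathcal V\cap H$. This is a contradiction. So $\gamma\asymp1$, and Lemma~\ref{lem:two} gives the other claims.

\emph{Necessity for $d=2$.} Mixing clearly implies ergodicity. Suppose that $G$ preserves a probability measure $\rho$ on $S^*\TT^2$, with projection $\bar\rho$ on $\TT^2$. Let $\phi_t$ be the stochastic flow. By the Wong--Zakai approximation, it almost surely lies in the $C^1$-closure of $G$, so it preserves $\rho$. By time reversal, $\phi_t^{-1}$ has the same law as $\phi_t$.

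By the random ergodic theorem \cite{Kif}, $\frac1n\log|\phi_n\cdot\xi|$ converges to a bounded, non-random function $\lambda(\xi)$. This function is almost surely $\phi_1$-invariant, and for unit representatives $\xi$,
\[
\int\lambda^2\,\dd\rho=\EE\int\lambda\log|\phi_1\cdot\xi|\,\dd\rho=-\EE\int\lambda\log|\phi_1^{-1}\cdot\xi|\,\dd\rho=-\int\lambda^2\,\dd\rho .
\]
So $\lambda=0$. As $d=2$ and $\det D\phi_t=1$, both Lyapunov exponents vanish $\bar\rho$-almost everywhere. Given $\epsilon>0$, we can therefore choose $\tau$, and then $\delta<\frac1{10}$, such that
\[
\EE\int\log\sup_{B(x,\delta)}\|D\phi_\tau\|\,\dd\bar\rho(x)<\epsilon\tau .
\]
The integrand is non-negative. Sum it over $n$ consecutive time blocks along the trajectory of $x$. By Markov's inequality, there is a point $x$ for which this sum is at most $2\epsilon n\tau$ with probability at least $\frac12$. On that event, $\phi_{n\tau}$ maps the ball $B(x,r)$, with $r=\delta e^{-2\epsilon n\tau}$, into a ball of radius $\delta$.

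Take a smooth probability density $f$ supported in $B(x,r)$, with $\|f\|_{H^s}\lesssim r^{-s-1}$. On the same event, the Fourier coefficient of $\Phi^0_{n\tau}(f-1)$ at $(1,0)$ has modulus at least $\frac12$. Exponential mixing would give $1\lesssim e^{-cn\tau}r^{-2s-2}$, which fails for small $\epsilon$ and large $n$. \qed

\subsection{Examples}\label{sec:examples2}
The pair $\sigma_1=\sin(y)\partial_x$, $\sigma_2=\sin(x)\partial_y$ is shown in \cite{CHV} to enhance dissipation, without a rate. It is ergodic, but it has fixed points and so is not controllable. The first flow maps the covector $(\xi,\eta)$ to $(\xi,\eta-t\xi\cos y)$. By Poincar\'e recurrence, an invariant measure on $S^*\TT^2$ is carried by $\{\xi\cos y=0\}$, and likewise by $\{\eta\cos x=0\}$. Its projection is then supported in $\{\cos x\cos y=0\}$, which contains no $G$-orbit. So there is no such measure, and $\td\asymp1+|\log\nu|$.

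For the pair $\sin^2(y)\partial_x$, $\sin^2(x)\partial_y$ one has $\cA=\{0\}$, but $G$ fixes every covector at the origin. This noise is not exponentially mixing, so $\inf_\nu\gamma(\nu)=0$ while $\mu\ge1$. Controllability therefore cannot be removed from Theorem~\ref{thm:main}.

\appendix
\section{Two Technical Lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:hom}]
Given $x_0$, choose fields $Y_1,\dots,Y_e$ of the form $g_*\sigma_k$ which form a basis at $x_0$. Then $s(t)=e^{t_1Y_1}\cdots e^{t_eY_e}$ belongs to $G$. There are a ball $B\subset\RR^e$ and a neighbourhood $O$ of $x_0$ such that, for each $x\in O$, the map $t\mapsto s(t)x$ is a diffeomorphism of $B$ onto a set containing $O$. An invariant field $V$ satisfies $V(s(t)x)=s(t)V(x)$, so it is smooth. The correspondence with the stabilizer follows from transitivity.

Now let $V$ be measurable. The times $t$ for which $e^{t\sigma_k}$ preserves $V$ almost everywhere form a subgroup of $\RR$ of positive measure, hence all of $\RR$. By Fubini's theorem, there is $x\in O$ such that $V(s(t)x)=s(t)V(x)$ for almost every $t$. So $V$ has a continuous version, and that version is invariant.

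Finally, write $s(t)$ as a word in the flows, with all times in $(-1,1)$. We see that for some $n$, the law of $g_nx$ has a non-zero absolutely continuous part for all $x\in O$. The walk preserves absolute continuity, so the singular part of a stationary measure is stationary. It therefore gives no mass to $O$, and hence vanishes. If $h$ is a stationary density, each $\min(h,b)$ is stationary by Jensen's inequality. By strict convexity of the $L^2$ norm, it is invariant under almost every $g$, and hence constant.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Let $\mathfrak n$ be the free nilpotent Lie algebra of step $N$ on generators $Z_1,\dots,Z_p$. For a word $(j_1,\dots,j_w)$ and $t\in\RR^w$, set
\[
b_a(t)=e^{t_1\operatorname{ad}Z_{j_1}}\cdots e^{t_{a-1}\operatorname{ad}Z_{j_{a-1}}}Z_{j_a},\qquad 1\le a\le w .
\]
The elements $\operatorname{Ad}(h)Z_j$, with $h$ a product of exponentials of generators, span $\mathfrak n$. Indeed, their span contains the generators and is stable under each $\operatorname{ad}Z_j$. Concatenate finitely many words $h\exp(0\cdot Z_j)h^{-1}$ and subdivide the times. This gives a word and a point $t^*\in(-1,1)^w$ at which the $b_a(t^*)$ span $\mathfrak n$.

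Near $t^*$ there are thus smooth functions $\beta^a_I$ with $\sum_a\beta^a_I(t)b_a(t)=Z_I$ for $|I|\le N$. Fix a smooth probability density $\varphi$ supported in that neighbourhood. All these choices depend only on $p$ and $N$.

Let $u$ be smooth, and set
\[
U(t)=e^{rt_1Y_{j_1}}\cdots e^{rt_wY_{j_w}},\qquad v=\int\varphi(t)\,U(t)u\,\dd t .
\]
For small $r$, every partial product has norm at most $2$ on $L^2$. Telescoping gives $\|U(t)u-u\|\le2w\,\Omega_Y(r,u)$, and so $\|v-u\|\le2w\,\Omega_Y(r,u)$.

We have $\partial_{t_a}U(t)=B_a(t)U(t)$, where $B_a(t)$ is the conjugate of $rY_{j_a}$ by the first $a-1$ factors. It is a section of $\cF$. Its Taylor polynomial of order $N$ in $r$ is obtained from $b_a(t)$ by the substitution $Z_I\mapsto r^{|I|}Y_I$. Thus $\sum_a\beta^a_IB_a-r^{|I|}Y_I$ is a section of $\cF$ of size $O_Y(r^{N+1})$. Integrating by parts in $t$, and using that a divergence has zero integral, we obtain
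\[
r^{|I|}Y_Iv=-\int\sum_a\partial_{t_a}(\varphi\beta^a_I)\,\bigl(U(t)u-u\bigr)\,\dd t+O_Y\bigl(r^{N+1}\|\dd_\cF u\|\bigr)
\]
in $L^2$. The constants in $O_Y$ depend on finitely many derivatives of $Y$. For $r\le r_0$ it follows that
\[
\|u-v\|+\sum_{1\le|I|\le N}r^{|I|}\|Y_Iv\|\le C(p,N)\,\Omega_Y(r,u)+r^N\|\dd_\cF u\| .
\]
For general $u$, apply this to a smooth $u'$ and use $\Omega_Y(r,u')\le\Omega_Y(r,u)+3\|u-u'\|$. Taking the infimum over $u'$ completes the proof.
\end{proof}

\end{document}
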